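\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\YY}{\mathbb{Y}}
\newcommand{\cO}{\mathcal{O}}

\begin{document}

\title[Matching rules for prescribed dynamics]{Matching rules for
prescribed dynamics:\\[2mm] A Jewett--Krieger theorem of finite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An ergodic action of $\ZZ^d$, with $d\ge 2$, is isomorphic to a strictly
ergodic shift of finite type whenever it is computable and the points of
its orbits can be evaluated and told apart by circuits of polynomial size.
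No self-similarity is assumed, and the matching rules add no spectrum of
their own. In particular, a finitely generated dense subgroup of the torus
is the spectrum of such a shift with pure point spectrum if and only if it
is computable. The theorem also applies to linearly repetitive subshifts,
nilsystems, horospherical actions and sequences of bijective block
substitutions. The last class shows that the bound on the circuits cannot
be omitted.
\end{abstract}

\maketitle

\section{Introduction}

Mathematical diffraction theory usually proceeds from a structure to its
spectrum. Given a model set or a substitution tiling, one determines its
diffraction measure, or its dynamical spectrum, which collects the
diffraction of everything that can be derived from it locally \cite{BLE}.
The squiral tiling is a typical case. Baake and Grimm \cite{BG} identified
its balanced diffraction as a singular continuous Riesz product, extended
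the analysis to binary bijective block substitutions, and drew attention to
the shortage of examples with continuous spectrum in more than one
dimension. Behind the search for examples stands an inverse problem: which
kinds of long-range order can be enforced by local rules?

Without locality, there is hardly any restriction. By the Jewett--Krieger
theorem and its extension to $\ZZ^d$, every free ergodic action has a
strictly ergodic model \cite{Wei}, and strictly ergodic subshifts are
unique ground states of suitable interactions of infinite range
\cite{Rad1}. Matching rules correspond to shifts of finite type (SFTs). Let
us call a strictly ergodic SFT a \emph{finite type model} of any system to
which it is measure-theoretically isomorphic. For $d=1$, only periodic
systems have such a model. For $d\ge 2$, the entropy must vanish, and the
question of what else can be said goes back to Radin \cite{Rad2,BR}.

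Two kinds of partial answers are known. The first concerns self-similar
structures. Mozes \cite{Moz} enforced planar block substitutions by rules
that are almost everywhere faithful, Goodman-Strauss \cite{Goo} treated
geometric inflations, and some torus rotations with quadratic
irrationalities are coded by Wang tiles \cite{Lab}; see also \cite{KLM}.
The second kind comprises the simulation theorems \cite{Hoc,DRS,AS,DR} and
their relatives, such as coloured rules for computable slopes \cite{FS} and
the criterion of Callard, Paviet Salomon and Vanier for subshifts with short
inductive descriptions \cite{Cal}. These are far more flexible, but deliver
the desired structure only as a factor. The SFT itself contains a hierarchy
of periodic grids, on which the computation takes place. It thus has
infinitely many rational eigenvalues, whatever the structure one started
from.

Here, we prove a general theorem with an isomorphism as its conclusion
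(Theorem~\ref{thm:main}). Roughly speaking, a computable ergodic action $T$
has a finite type model as soon as $T^m x$ can be calculated with an effort
that is polynomial in the number of digits of $m$, and accurately enough to
distinguish it from the neighbouring points of the orbit. The exact
condition is Definition~\ref{def:eff}. For aperiodic pure point spectra of
finite rank, this solves the inverse problem completely: computability is
the only obstruction (Theorem~\ref{thm:pp}). Section~\ref{sec:cont} treats
several classes with continuous spectrum. There, we also find a computable
relative of the squiral that is not even a factor of a uniquely ergodic
SFT, so that some bound on the computational effort is necessary. We do not
obtain a characterisation of all systems with a finite type model.

The proof keeps the computing grids, but makes them elastic, and locks them
to the system that they compute. We build on the self-simulating tile sets
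of Durand, Romashchenko and Shen \cite{DRS}, with the slots of \cite{DR}
for minimality. Deformed grids appear in Katok's work on multi-dimensional
flows \cite{Kat} and, for SFTs, in \cite{GS}. The main difficulty is that a
supertile must find a reference point that depends on the orbit alone, while
it is too small to inspect every site that it covers. For this, we use
Pollard's kangaroo walk \cite{Pol} and minimal hash values \cite{Bro}, much
as in the synchronisation protocols of \cite{DKK,BDG}, together with a
pseudorandom generator of Forbes and Kelley \cite{FK}, which is recalled in
the Appendix.

\section{Efficient systems and block rules}

Throughout, $d\ge 2$ is fixed, $|m|$ is the maximum norm, and
$e_1,\dots,e_d$ is the standard basis of $\ZZ^d$. A \emph{system} is an
ergodic, measure-preserving action $T$ of $\ZZ^d$ on a standard probability
space $(X,\nu)$. Circuits are Boolean, their size counts inputs, outputs
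and gates, and integers are written in binary. We write $x|a$ for the first
$a$ digits of a sequence $x$.

\begin{definition}\label{def:eff}
A system is \emph{efficient} if it can be realised on $X=\{0,1\}^{\NN}$ in
such a way that there are integers $a_1\le a_2\le\dots$ and circuits $C_n$,
of size polynomial in $n$, with the following properties.
\begin{itemize}
\item[(E1)] All $x$ outside a set of measure $\cO(n^{-2})$ are
\emph{$n$-good}. This means that
\[
   (T^m x)|a_n \, = \, C_n\bigl(x|a_{n+1},\, m\bigr)
   \qquad\text{for all } |m|\le 2^n,
\]
and that these strings are pairwise distinct.
\item[(E2)] There are algorithms that produce $C_n$ from $n$, and that
approximate the measure of a given cylinder set to a given accuracy.
\end{itemize}
\end{definition}

No bound is imposed on the running times in (E2). Note that any event which
depends on finitely many digits of finitely many points $T^m x$ has a
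computable probability, as one sees by using (E1) with large $n$.

Our hierarchy will have the scales
\[
   n_k = 2^{k!},\quad N_k = 2^{n_k},\quad P_k = N_2\cdots N_{k-1},\quad
   H_k = N_k^{3/4},\quad s_k = 2^{\sqrt{n_{k-1}}}\qquad (k\ge 3).
\]
Here, $P_k$ is the side length of a supertile of level $k$, and $s_k$
measures the amount of data that it can handle. For every $C$ and all large
$k$, one has
\begin{equation}\label{eq:scales}
   n_k^C + 2^{n_{k-2}^C} \le s_k
   \qquad\text{and}\qquad s_{k+1}^C + P_k^C \le N_k .
\end{equation}
Let $J_k=\{0,\dots,N_k-1\}^d$. The \emph{depth} of $j\in J_k$ is
$\delta(j)=\min_i\min(j_i,N_k-1-j_i)$, and the \emph{core} $J_k^{\circ}$
consists of all $j$ with $\delta(j)\ge 3H_k$.

A \emph{block rule} consists, for all large $k$, of an alphabet
$A_k=\{0,1\}^{\ell_k}$ and of maps
\[
   v_k\colon A_{k+1}\to\{0,\dots,P_k-1\}^d
   \qquad\text{and}\qquad
   \varrho_k\colon A_{k+1}\times J_k\to A_k ,
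\]
where each $\varrho_k(b,\cdot)$ is onto and vanishes outside the core. The
map $\varrho_k$ is a block substitution, and $v_k(b)$ is a vector by which
the core of the block is to be displaced. We call the rule
\emph{economical} if there are circuits $E_k$ and $F_k$, computable from
$k$ and together described by at most $s_k$ bits, such that
\begin{itemize}
\item $v_k(b)$ is the initial segment of the string that arises from $b$,
padded with zeros, by $|J_k^{\circ}|$ successive applications of $E_k$;
\item $\varrho_k(b,j)=F_k\bigl(b,v_k(b),j\bigr)$ for all $j\in J_k^{\circ}$.
\end{itemize}

\section{An elastic hierarchy of Wang cubes}\label{sec:wang}

Fix an economical block rule. A \emph{tile} is a $2d$-tuple of colours, one
for each face of a cube, and adjacent tiles in a \emph{tiling} of $\ZZ^d$
agree on their common face. For each large $k$, we define tiles of level
$k$, whose colours are strings of $s_k^2$ bits. They will assemble into
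blocks of shape $J_k$, each of which behaves like one tile of level $k+1$.
All data are padded with zeros to fixed lengths. Write $N=N_k$, $H=H_k$ and
$M=\sqrt N$. The cells of depth less than $M$ form the \emph{margin} of the
block, and the others form a cube $I$.

Every tile has a \emph{position} in $J_k$. Every colour begins with $2d$
bits that encode a vector in $\{-1,0,1\}^d$, its \emph{slip}. It also
contains a \emph{label}, which is $j \bmod N$ for the face between the
positions $j$ and $j+e_i$, and an \emph{advice}
$\alpha=(\alpha_3,\dots,\alpha_k)$ with $\alpha_l\in\{0,1\}^{s_l}$. The
advice is the same on all faces of a tile. It is \emph{correct} if each
$\alpha_l$ describes $(E_l,F_l)$, or is zero where the rule is not yet
defined. We fix an algorithm that prints the correct strings one after the
other. At level $k$, we admit only advice that is consistent with the first
$k$ steps of its run.

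\smallskip
\emph{The margin.}
The cells $(h,\tau,1,\dots,1)$ with $1\le h,\tau\le M/2$ hold the
space-time diagram of a fixed deterministic universal Turing machine, which
must have accepted by the time $\tau=M/2$. The row $\tau=1$ contains a
program $\pi$, the number $k$ and, on parallel tracks, $2d+1$ arbitrary
strings of length $s_{k+1}^2$. The $h$th bit of each string is copied along
a \emph{wire}, which is a path of cells. It first runs to $(h,\dots,h)$, one
coordinate being raised at a time. For the first $2d$ strings, it continues
straight to the corresponding face of the block. For the last string, it
continues towards $(M+h,\dots,M+h)$, again one coordinate at a time, and
stops just before entering $I$. In either case, the bit appears in the
colour of the face where the wire ends. Each cell on such a wire has a
coordinate equal to $h$ or $M+h$. So, only boundedly many wires pass through
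any cell, and none passes through a corner of the block.

The cells of depth $0$ also store the slips of their outward faces. These
must be constant along each face of the block, and must agree with the first
$2d$ bits that the wires deliver there. All other faces of margin cells have
slip $0$.

In this way, each margin cell has a \emph{state} from a set of bounded
size, and all our requirements are conditions on the states of a cell and
of its neighbours in the margin of the same block. A \emph{margin tile} is
given by an advice, a margin position, and an admissible choice of these
states. A face between two margin cells of the same block shows both of
their states.

\smallskip
\emph{The slots.}
An \emph{exhibit} consists of a matching $2\times\dots\times 2$ patch of
margin tiles (with the advice left open), placed at the centre of a cube of
side $2d+6$, and of a function $w$ from this cube to $\ZZ^d$. We require
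that $w$ vanishes on the surface layer of the cube, that its increments lie
in $\{-1,0,1\}^d$, and that they equal the slips across all faces of the
$2^d$ tiles. Increments are always taken in the positive coordinate
directions.

An exhibit is specified by one margin position and a bounded amount of
further data. The candidates can thus be numbered explicitly by
$\cO(MN^{d-1})$ consecutive integers. The slab
$\{j_1<2H,\ \delta(j)\ge H\}$ has room for a number of disjoint cubes of
side $2d+6$ that is of order $HN^{d-1}$, and we allot them to the candidates
in lexicographic order. If a candidate is an exhibit, the $2^d$ central
cells of its cube form a \emph{slot}. For $v\in\{0,\dots,P_k-1\}^d$, define
$u\colon J_k\to\ZZ^d$ by $u=w$ on the cubes of the exhibits, and by
\[
   u_i(j) \, = \, \min\bigl(v_i,\,\max(\delta(j)-2H,0)\bigr)
\]
elsewhere. Then, $u$ has increments in $\{-1,0,1\}^d$, vanishes at depth
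less than $H$, and equals $v$ on the core.

\smallskip
\emph{The interior.}
An \emph{interior tile} has an advice $\alpha$, a position $j\in I$ outside
the slots, and a \emph{message} $(b,v)$, with $b\in\{0,1\}^{s_k}$ and $v$ as
above. Its faces towards other such positions show the message, and have the
increments of $u$ as slips. Its faces towards the margin have slip $0$ and,
where a wire ends, show the corresponding bit of $(\alpha,b)$. A face
towards a slot carries the colour that the exhibit has there, including the
label of the latter. We call such a face \emph{false}.

Next, fix a path that visits the cells of the core row by row, reversing its
direction at each turn. The faces crossed by it carry a further string of
$s_k$ bits. Let $(E,F)$ be the circuits described by $\alpha_k$, or constant
circuits if $\alpha_k$ is ill-formed. Each tile on the path applies $E$ to
the incoming string and passes the result on. The first tile starts from
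$b$, and the last one requires its result to begin with $v$. The
\emph{letter} of a core tile is $F(b,v,j)$, while all other tiles have the
letter $0$.

\smallskip
\emph{The program.}
On input of $k$, of $2d$ strings and of $(\alpha,b)$, the program $\pi$ is
to accept precisely when the strings form a tile of level $k+1$ that has the
letter $b$ and an advice beginning with $\alpha$. This condition refers to
the text of $\pi$, but, given this text, it can be decided in time
polynomial in $s_{k+1}$. Kleene's recursion theorem thus provides such a
program, with polynomial running time, as in \cite{DRS}. By
Eq.~\eqref{eq:scales}, there is a $k_0$ such that the computation, the wires
and the slots fit into their places for all $k\ge k_0$. We may assume that
$Q:=P_{k_0}>4d$.

\smallskip
A tile $t$ of level $k+1$ with correct advice and letter $b$ now defines a
block $\sigma_k(t)$. It has the message $(b,v_k(b))$, its slots contain the
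exhibits, and its wires deliver the colours of $t$. Two such blocks match if
and only if the two tiles do. Call a tiling \emph{closed} if its slips are
the increments of a function $\ZZ^d\to\ZZ^d$, which is a condition on
elementary squares. Let $\YY_k$ be the space of closed tilings of level $k$.

\begin{lemma}\label{lem:split}
For\/ $k\ge k_0$, every tiling in\/ $\YY_k$ has correct advice. It is the
translate of\/ $\sigma_k(y)$ by\/ $j$ for a unique pair\/
$(y,j)\in\YY_{k+1}\times J_k$, which depends continuously on the tiling.
\end{lemma}

\begin{proof}
Adjacent tiles have consecutive positions modulo $N$, unless one of the two
faces is false. Hence, every tiling contains an interior tile. The label of
a face between two cells of $I$ occurs on no margin tile, and thus on no
false face. So, every interior tile belongs to a complete copy of $I$ minus
the slots, with a constant message.

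The cubes of two different copies are disjoint. Otherwise, their
intersection is a box in which every cell belongs to a slot of one of them.
As slots lie at distance at least $H-M$ from the surface of $I$, all sides
of this box are at least $H-M$. But then, the slots of either copy fill less
than half of it, which is a contradiction. It follows that no false face of
another copy lies within distance $3M$ of a given one. The positions thus
propagate through this neighbourhood, and force further copies at the
displacements $\pm Ne_i$. This gives a unique grid of blocks.

By the same disjointness, slots contain only margin tiles. Each of them has
$d$ faces on the surface of the slot, which determine its position. One of
these faces also shows its state, unless all of them are outward faces of a
block. In that case, the position is a corner, whose state consists of the
slips on these very faces. Hence, each slot contains its exhibit.

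The machine ensures that each block represents a tile of level $k+1$ whose
advice extends the given one, and these tiles form a tiling $y$. By
iteration, the advice is never refuted, so it is correct at all levels. The
path through the core then forces $v=v_k(b)$, and each block is of the form
$\sigma_k(t)$. Finally, the slips inside a block are the increments of $u$,
which vanishes near the surface, and those across the surface are the slips
of $t$. So, $\sigma_k(y)$ is closed if and only if $y$ is. Continuity
follows from uniqueness and compactness.
\end{proof}

\begin{lemma}\label{lem:min}
The space\/ $\YY_{k_0}$ is non-empty and minimal.
\end{lemma}

\begin{proof}
The patches $\sigma_{k_0}\cdots\sigma_k(t)$ are closed and arbitrarily
large, which gives the first claim. For the second, it suffices by
Lemma~\ref{lem:split} to show that any $2\times\dots\times2$ patch of a
tiling in $\YY_k$ occurs in every $\sigma_k\sigma_{k+1}(t)$.

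Suppose first that all its cells lie in margins. Take the function whose
increments are the slips and which vanishes at one cell of the patch. Its
coordinates are bounded by $d+1$ on the patch and the adjacent cells. Clip
them to $[-\delta',\delta']$, where $\delta'$ is the depth within the
surrounding cube of side $2d+6$. This turns the patch into an exhibit, so it
occurs in every block.

Otherwise, the patch lies in a single block, at depth at least $M-1$. This
part of $\sigma_k(t')$ depends only on the letter of $t'$, and all letters
occur in $\sigma_{k+1}(t)$.
\end{proof}

We now let the slips deform the grid. Given $y\in\YY_{k_0}$ and any function
$U\colon\ZZ^d\to\ZZ^d$ whose increments are its slips, place the tile $y_m$
at the site $Qm+U(m)$, and leave all other sites blank. Let $\XX$ be the set
of the resulting configurations.

\begin{prop}\label{prop:rules}
The space\/ $\XX$ is a non-empty, minimal SFT. For\/ $k\ge k_0$, each of its
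elements carries a locally derivable family of supertiles of level\/ $k$.
Each supertile has a letter in\/ $A_k$, an anchor\/ $c\in\ZZ^d$ and a body\/
$c+[0,P_k-Q]^d$, with the following properties.
\begin{enumerate}
\item The bodies of level\/ $k$ are disjoint, and cover all but a fraction\/
$\cO(1/P_k)$ of every sufficiently large cube.
\item Every body of level\/ $k$ lies in one of level\/ $k+1$. A supertile of
level\/ $k+1$ with anchor\/ $c$ and letter\/ $b$ contains one supertile of
level\/ $k$ for each\/ $j\in J_k$, which has the letter\/ $\varrho_k(b,j)$.
For\/ $j\in J_k^{\circ}$, its anchor is\/ $c+P_kj+v_k(b)$, and the pattern
on its body depends only on\/ $b$ and\/ $j$.
\end{enumerate}
\end{prop}

\begin{proof}
The supertiles are the patches $\sigma_{k_0}\cdots\sigma_{k-1}(t)$ from
Lemma~\ref{lem:split}, anchored at the site of their lowest corner tile. By
induction on $k$, the anchors of adjacent supertiles differ by $P_ke_i$ plus
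the slip between them, and the $j$th child of a supertile of level $k+1$ has
the anchor $c+P_kj+u(j)$. Since $|u(j)|\le\delta(j)$, the body of the child
lies in that of the parent.

It also follows that distinct anchors of level $k$ are at least $P_k-d$
apart, so the bodies are disjoint. Moreover, every site lies within distance
$(P_k+d)/2$ of an anchor. Indeed, take the nearest anchor in the
$\ell^1$-norm. If one coordinate differed by more than $(P_k+d)/2$, the next
anchor in that direction would be nearer. This proves (1) and (2), and
minimality follows from Lemma~\ref{lem:min}.

The elements of $\XX$ satisfy three local rules. Each tile has matching
tiles at the $2d$ sites prescribed by its slips, distinct tiles are at least
$Q-d$ apart, and every site is within distance $Q$ of a tile. Conversely,
assume these rules. The moves to the prescribed neighbours commute, because
the two routes round an elementary square end within distance $4$ of each
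other. Starting from one tile, we thus trace out an element of $\XX$. Since
$(Q+d)/2<Q-d$, it leaves no room for further tiles.
\end{proof}

\section{Synchronisation}

From now on, $(X,\nu,T)$ is efficient and $k$ is large. We set
\[
   \ell_k = a_{2n_{k-1}+1}, \qquad A_k=\{0,1\}^{\ell_k},
   \qquad \lambda_k(x) = x|\ell_k .
\]
By Eq.~\eqref{eq:scales}, any polynomial in $n_k$ and $|A_{k-1}|$ is
eventually smaller than $s_k$. For $b\in A_{k+1}$ and $|m|\le N_k^2$, call
$\omega(m)=C_{2n_k}(b,m)$ the \emph{name} of the site $m$. If
$b=\lambda_{k+1}(x)$ and $x$ is $2n_k$-good, the names are distinct, and
$\omega(m)$ begins with $\lambda_k(T^mx)$.

A supertile with anchor $c$ is meant to have the letter $\lambda_k(T^cx)$.
We want the anchors to be functions of $x$ as well. To this end, a supertile
aligns its core with a reference point that hardly depends on where the
supertile itself is anchored.

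\begin{lemma}\label{lem:sync}
There is a random map\/ $z_k\colon A_{k+1}\to\ZZ^d$, drawn from an explicit
finite family, with the following properties. Each realisation is calculated
by\/ $|J_k^{\circ}|$ applications of a circuit of size polynomial in\/
$n_k$. For each\/ $b$, the vector\/ $z_k(b)$ is uniformly distributed
modulo\/ $P_k$. For each\/ $|m|\le P_{k+1}$, the relation
\begin{equation}\label{eq:sync}
   z_k\bigl(\lambda_{k+1}(T^mx)\bigr) + m \, = \,
   z_k\bigl(\lambda_{k+1}(x)\bigr)
\end{equation}
fails with probability at most\/ $4^{-k}$, taken over\/ $x$ and\/ $z_k$.
\end{lemma}

\begin{proof}
Put $P=P_{k+1}$, $B=P_k$, $G=B^{3d}$ and $R=BP/G$. We use two independent
random functions of the names. The first, $g$, takes values in
$\{1,\dots,G\}$. The $i$th bit of $g(\omega)-1$ is the value at $(\omega,i)$
of the function from Lemma~\ref{lem:FK} in the Appendix, with $t=10n_k$. The
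second, $h$, is a uniformly chosen affine map of the finite field whose
elements are the strings of length $a_{2n_k}$. Its values, read as integers,
are uniform and pairwise independent.

For each $y\in\{0,\dots,BP-1\}^{d-1}$, a walker starts at $(0,y)$ and visits
$R$ sites, jumping from $m'$ to $m'+g(\omega(m'))\,e_1$. Let $S$ be the set
of all visited sites, so that
\[
   |S| \, = \, (BP)^d/G \, = \, N_k^d/B^d \, < \, |J_k^{\circ}| .
\]
Take the site of $S$ with the least value of $h\circ\omega$, ties being
broken lexicographically. We obtain $z_k(b)$ by adding to it an independent
random vector, uniform in $\{0,\dots,P_k-1\}^d$ and the same for all $b$.
The calculation needs to remember only $b$, the current site, a counter and
the best site so far. One application of the circuit treats one site, and
the circuit idles once the result is written.

Now, fix $m$, and let $x$ and $T^mx$ be $2n_k$-good. Let $S$ belong to $x$,
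and let $S'$ be the set for $T^mx$, translated by $m$. Then, $S'$ is
produced by the same jumps as $S$, from the starting points $m+(0,y)$. All
sites involved have norm at most $2BP\le N_k^2$, hence distinct names. All
but a fraction $d/B$ of the lines used for $S$ are also used for $S'$.

On a common line, the two walkers start at most $P$ apart. Always move the
one that is behind, so that no site is used twice, and suppose for a moment
that the jumps are independent and uniform. The expected number of moves
until the gap is at most $G$ is at most $2P/G$. From then on, the gap
remains at most $G$, and each move closes it with probability $1/G$. The
expected number of moves until the walkers meet is thus at most
$2P/G+G\le 3P/G$. By Markov's inequality, more than $RB^{-1/2}$ moves are
needed with probability at most $3B^{-1/2}$.

This event is recognised by an automaton that reads the jumps of the sites
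from left to right, and stores two positions, a counter and one jump. By
Lemma~\ref{lem:FK}, its probability under $g$ is at most $4B^{-1/2}$. Once
the walkers have met, they follow the same path. Hence, the expectation of
$|S\triangle S'|$ is $\cO(B^{-1/2}|S|)$.

Call a site \emph{low} if its value of $h\circ\omega$ lies in the lowest
fraction $B^{1/4}/|S|$ of the range. The probability that $S\triangle S'$
contains a low site is $\cO(B^{-1/4})$. By Chebyshev's inequality, the
probability that $S$ contains none is at most $B^{-1/4}$. Outside these two
events, $S$ and $S'$ have the same best site, and Eq.~\eqref{eq:sync} holds.
The total probability of failure is $\cO(n_k^{-2}+B^{-1/4})$, which is below
$4^{-k}$ for large $k$.
\end{proof}

We use these maps at even levels only. Put $v_k=z_k \bmod P_k$ for even $k$,
and $v_k=0$ for odd $k$. Define $c_k(x)\in\{-P_k+1,\dots,0\}^d$ by
\[
   c_k(x)\equiv z_k\bigl(\lambda_{k+1}(x)\bigr)\quad (k\text{ even}),
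   \qquad c_k(x)\equiv c_{k+1}(x) \quad (k\text{ odd}),
\]
both modulo $P_k$, and let $b_k(x)=\lambda_k(T^{c_k(x)}x)$. These will be
the anchor and the letter of the supertile of level $k$ at the origin.

\begin{lemma}\label{lem:chain}
There is a computable choice of the maps\/ $z_k$ such that, for almost
every\/ $x$ and all sufficiently large\/ $k$,
\begin{enumerate}
\item the point\/ $T^{c_k}x$ is\/ $2n_{k-1}$-good;
\item $c_k=c_{k+1}+P_kj_k+v_k(b_{k+1})$ for some\/ $j_k\in J_k$ with\/
$\delta(j_k)\ge 4H_k$;
\item $c_k(T^{e_i}x)=c_k(x)-e_i$ for\/ $1\le i\le d$.
\end{enumerate}
\end{lemma}

\begin{proof}
First, choose the $z_k$ independently at random. Then, each $c_k$ is
uniformly distributed and independent of $x$, so (1) fails with probability
$\cO(n_{k-1}^{-2})$. In (2), the congruence modulo $P_k$ is trivial for odd
$k$. For even $k$, it follows from Eq.~\eqref{eq:sync} with $m=c_{k+1}$,
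which is independent of $(x,z_k)$. The vector $j_k$ is then within distance
$2$ of $-c_{k+1}/P_k$, and has the required depth except with probability
$\cO(N_k^{-1/4})$. Finally, (3) follows from Eq.~\eqref{eq:sync} with
$m=e_i$, at level $k$ or $k+1$, unless $c_k$ lies on the surface of its
cube.

Let $\varepsilon_k$ be the measure of the set of $x$ for which one of the
claims fails at level $k$. It is a computable function of at most two
consecutive maps, and has expectation $\cO(4^{-k})$. Now, fix the maps one
after the other, so that the choice of $z_k$ increases the conditional
expectation of $\sum_l\varepsilon_l$ by less than $2^{-k}$. Only three terms
depend on $z_k$, so such a choice can be found by a finite search. We obtain
$\sum_l\varepsilon_l<\infty$, and the Borel--Cantelli lemma applies.
\end{proof}

\section{Finite type models}

It remains to define the substitutions. Outside the core, $\varrho_k(b,j)=0$.
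The core positions $(3H_k+i,3H_k,\dots,3H_k)$ with $0\le i<|A_k|$ list all
letters of $A_k$. At all other core positions, which we call
\emph{regular}, we set
\[
   \varrho_k(b,j) \, = \,
   r_k\Bigl( C_{2n_k}\bigl(b,\,P_kj+v_k(b)\bigr)\big|\,\ell_k \Bigr).
\]
Here, $r_k\colon A_k\to A_k$ is the identity, except at certain even levels,
where it replaces untypical letters by a typical one. This is the step that
corresponds to the classic proofs of the Jewett--Krieger theorem.

For $b\in A_k$ and $i\le k$, let $f_i(b)$ be the frequency vector of the
letters of level $i$ in the iterated substitution of $b$. So, $f_i(b)$ is
the point mass at $b$ when $k=i$, and the average of the vectors
$f_i(\varrho_{k-1}(b,j))$ over $j\in J_{k-1}$ otherwise. We use the
$\ell^1$-norm. For $i'<i$, the vector $f_{i'}(b)$ is the image of $f_i(b)$
under a fixed stochastic matrix.

\begin{lemma}\label{lem:test}
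Let\/ $k$ be even, $i<k$ and\/ $b^*\in A_k$, and suppose the substitutions
below level\/ $k$ to be defined. One can compute a circuit\/
$r\colon A_k\to A_k$, of size polynomial in\/ $n_k$ and\/ $|A_{k-1}|$, such
that\/ $\|f_i(r(b))-f_i(b^*)\|\le 3\cdot 2^{-i}$ for all\/ $b$, and\/
$r(b)=b$ whenever\/ $\|f_i(b)-f_i(b^*)\|\le 2^{-i}$.
\end{lemma}

\begin{proof}
By Hoeffding's inequality and a union bound over $A_k\times A_i$, there is a
list of $\cO(4^i|A_i|^2\ell_k)$ positions $j$ over which the average of
$f_i(\varrho_{k-1}(b,j))$ is within $2^{-i}$ of $f_i(b)$, for all $b$ at
once. Such a list can be found by exhaustive search. As $k-1$ is odd, we have
$v_{k-1}=0$, and $\varrho_{k-1}$ is given by a circuit of size polynomial in
$n_{k-1}$. The values of $f_i$ on $A_{k-1}$ can be stored in a table. Let
$r(b)=b$ if the average over the list is within $2\cdot2^{-i}$ of
$f_i(b^*)$, and $r(b)=b^*$ otherwise.
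\end{proof}

We run through the even levels with a counter $i$, which starts at a large
value. At level $k>i$, we calculate
\begin{equation}\label{eq:test}
   \nu\bigl\{x : \|f_i(b_k(x))-f_i(b^*)\|>2^{-i}\bigr\}
\end{equation}
for all $b^*\in A_k$, up to an error of $2^{-i-1}$. If one of the results is
below $2^{-i}$, we take $r_k$ from Lemma~\ref{lem:test} for this $b^*$, and
increase $i$ by $1$. Otherwise, $r_k$ is the identity. Whether or not the
counter tends to infinity, this defines a computable block rule. It is
economical by Lemmas~\ref{lem:sync} and \ref{lem:test} and
Eq.~\eqref{eq:scales}. We can now prove our main result.

\begin{theorem}\label{thm:main}
For\/ $d\ge 2$, every efficient action of\/ $\ZZ^d$ is
measure-theoretically isomorphic to a strictly ergodic shift of finite type.
\end{theorem}

\begin{proof}
Let $\XX$ be the minimal SFT that Proposition~\ref{prop:rules} attaches to
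our rule. The correction with index $i$ changes $b_k(x)$ with probability at
most $2^{1-i}$. By the Borel--Cantelli lemma, $r_k(b_k)=b_k$ for almost
every $x$ and all large $k$. With parts (1) and (2) of
Lemma~\ref{lem:chain}, this gives
\[
   b_k = \varrho_k(b_{k+1},j_k) \quad\text{and}\quad
   c_k = c_{k+1}+P_kj_k+v_k(b_{k+1}) \qquad\text{for all } k\ge k(x).
\]
For large $K$, choose $y_K\in\XX$ with a supertile of level $K+1$ that has
the anchor $c_{K+1}$ and the letter $b_{K+1}$. This is possible because all
letters occur. Then, $y_K$ has a supertile with the data $(c_k,b_k)$ for
every $k(x)\le k\le K$, and the pattern on its body does not depend on $K$.
These bodies exhaust $\ZZ^d$, since $|c_k|<P_k$ and $\delta(j_k)\ge4H_k$. So,
the $y_K$ converge to an element $\varPhi(x)$ of $\XX$. By local
derivability, its supertile of level $k$ at the origin has the data
$(c_k,b_k)$ for all large $k$.

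The map $\varPhi$ is measurable, and it commutes with the actions by
Lemma~\ref{lem:chain}(3). By Lemma~\ref{lem:chain}(1), we have
\[
   x|a_{2n_{k-1}} \, = \, C_{2n_{k-1}}(b_k,-c_k)
\]
for all large $k$, so $\varPhi$ is injective on a set of full measure. It is
thus an isomorphism between $\nu$ and an ergodic measure on $\XX$.

Next, we show that the counter tends to infinity. For $i\ge k_0$, the vector
$f_i(b_k(x))$ counts, up to normalisation, the anchors of level $i$ with a
given letter in the body of level $k$ at the origin of $\varPhi(x)$. By the
pointwise ergodic theorem for cubes that contain the origin, it converges to
a constant vector as $k\to\infty$, for almost every $x$. The same then holds
for smaller $i$. For fixed $i$, the minimum of \eqref{eq:test} over $b^*$
thus tends to $0$, and the counter cannot remain at $i$.

If the correction with index $i$ is made at level $k$, every $b\in A_{k+1}$
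satisfies
\begin{equation}\label{eq:uniform}
   \|f_i(b)-f_i(b^*)\| \, \le \, 3\cdot2^{-i}+\cO(N_k^{-1/4}),
\end{equation}
because all but a fraction $\cO(N_k^{-1/4})$ of the positions are regular.
Now, let $\varphi$ be a function on $\XX$ that depends on finitely many
sites. The children in the core fill almost all of a supertile of level $i$,
and their patterns are determined by its letter. So, up to an error that
vanishes as $i\to\infty$, the average of $\varphi$ over the body depends only
on this letter. By Eq.~\eqref{eq:uniform} and
Proposition~\ref{prop:rules}(1), the averages of $\varphi$ over all
sufficiently large cubes, in all elements of $\XX$, agree up to an error that
also vanishes as $i\to\infty$. Hence, $\XX$ is uniquely ergodic.
\end{proof}

\begin{remark}
Every SFT is topologically conjugate to the tiling space of a finite set of
Wang cubes. If each mismatch costs one unit of energy, an efficient system
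thus becomes the unique translation invariant ground state of a
nearest-neighbour interaction. Our tile sets are very large, and we have made
no attempt to reduce them.
\end{remark}

\section{Pure point spectra}

In applications, the digits often come from real coordinates. Let
$\phi_1,\phi_2,\ldots\colon X\to[0,1)$ be a finite or infinite sequence of
measurable functions that separates points. Assume that their distributions
have uniformly bounded densities, and that their joint distributions are
computable on dyadic boxes. Let $\phi^{(n)}$ be the vector of the first
$q(n)$ of them, where $q$ is computable, non-decreasing and polynomially
bounded, and eventually includes every function.

\begin{lemma}\label{lem:real}
Suppose that there is a constant\/ $C$ such that the following holds for
all\/ $x$ outside a set of measure\/ $\cO(2^{-n})$. The vectors\/
$\phi^{(n)}(T^mx)$ with\/ $|m|\le2^n$ are\/ $2^{-Cn}$-separated. For\/
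$p\ge Cn$, they are obtained modulo\/ $1$, up to an error of\/ $2^{-p}$,
from\/ $m$ and the first\/ $p+Cn$ binary digits of the entries of\/
$\phi^{(n)}(x)$, by a circuit that is computable from\/ $(n,p)$ and has size
polynomial in\/ $p$. Then, the system is efficient.
\end{lemma}

\begin{proof}
Take $C\in\NN$ and put $p_n=(C+d+1)n^2$. List the digits of all $\phi_i$ so
that the first $a_n=q(n)p_n$ of them are the first $p_n$ digits of the
entries of $\phi^{(n)}$. For $p=p_n+(d+1)n$, we have $p+Cn\le p_{n+1}$.
Truncating the output of the circuit gives the true digits, unless an entry
of some $\phi^{(n)}(T^mx)$ is within $2^{-p}$ of a multiple of $2^{-p_n}$.
This has probability $\cO(q(n)2^{-n})$. The strings are distinct because
$p_n>Cn$.
\end{proof}

In the opposite direction, we have the following restriction. Its first part
is well known; compare \cite{HM}. A real vector is \emph{computable} if some
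algorithm approximates it to any given accuracy.

\begin{lemma}\label{lem:comp}
The invariant measure of a uniquely ergodic SFT is computable, and so is each
of its eigenvalues in\/ $\TT^d=\RR^d/\ZZ^d$.
\end{lemma}

\begin{proof}
Consider the least and the greatest frequency of a given pattern among all
locally admissible patterns on a cube of side $n$. These numbers enclose the
measure of its cylinder. They converge to it, because every limit of the
corresponding empirical measures is an invariant measure on the SFT.

An eigenvalue $\gamma$ is an atom of the spectral measure $\mu$ of the
indicator function of some cylinder. Fix a rational number
$0<\kappa<\mu(\{\gamma\})$. The functions
\[
   h_n(\xi) \, = \int_{\TT^d}\Bigl|\, n^{-d}\!\!\sum_{m\in\{0,\dots,n-1\}^d}
   \!\! \mathrm{e}^{2\pi\mathrm{i}\, m(\eta-\xi)}\Bigr|^2\,\mathrm{d}\mu(\eta)
\]
are trigonometric polynomials with computable coefficients, and
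$\inf_n h_n(\xi)=\mu(\{\xi\})$. So, one can enumerate open rational balls
whose union is the complement of the finite set
$\{\xi:\mu(\{\xi\})\ge\kappa\}$. Take a closed rational ball that meets this
set only in $\gamma$, and remove the enumerated balls one by one. By
compactness, the diameter of the remainder tends to $0$, which locates
$\gamma$ to any accuracy.
\end{proof}

A system with pure point spectrum is determined by its group
$\varGamma\subset\TT^d$ of eigenvalues. The action is free precisely when
$\varGamma$ is dense. For a subshift, pure point spectrum is equivalent to
pure point diffraction, and $\varGamma$ is generated by the positions of the
Bragg peaks \cite{BL}.

\begin{theorem}\label{thm:pp}
Let\/ $\varGamma$ be a finitely generated, dense subgroup of\/ $\TT^d$,
with\/ $d\ge2$. There is a strictly ergodic SFT with pure point spectrum and
eigenvalue group\/ $\varGamma$ if and only if\/ $\varGamma$ is generated by
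computable vectors.
\end{theorem}

\begin{proof}
Necessity is Lemma~\ref{lem:comp}. Conversely, let $X$ be the group of
homomorphisms $x\colon\varGamma\to\RR/\ZZ$, with Haar measure and the action
$(T^mx)(\gamma)=x(\gamma)+m\gamma$. The torsion subgroup of $\varGamma$ is
finite, so the elements of infinite order are dense and generate $\varGamma$.
For each of them, $x(\gamma)$ is uniformly distributed.

As coordinates, we take $x(\gamma)$ for finitely many generators of infinite
order and then, for each $n$, for $d$ further elements $\gamma_{n,i}$ of
infinite order with $|\gamma_{n,i}-2^{-n-3}e_i|<2^{-n-4}/d$. These can be
found by search. The joint distributions are computable, because the
relations between the generators are finitely generated. If
$0<|m|\le2^{n+1}$ and $|m_i|=|m|$, the number $m\gamma_{n,i}$ has distance at
least $2^{-n-4}$ from $\ZZ$, which gives the separation in
Lemma~\ref{lem:real}. The circuits add $m\gamma$, with sufficiently many
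digits of $\gamma$ built in. Theorem~\ref{thm:main} now applies.
\end{proof}

For instance, some finite set of Wang tiles enforces a pure point spectrum
that is exactly the cyclic group generated by $(\pi,\pi^2)$ modulo $\ZZ^2$.

\section{Continuous spectra}\label{sec:cont}

Let us turn to classes in which singular continuous and absolutely continuous
components occur.

\begin{theorem}\label{thm:classes}
Each of the following systems has a finite type model.
\begin{enumerate}
\item An aperiodic, linearly repetitive subshift on\/ $\ZZ^d$ whose set of
legal patterns is decidable.
\item An ergodic action of\/ $\ZZ^d$ by translations on a compact
nilmanifold\/ $G/\varLambda$, with\/ $G$ connected and simply connected,
provided that the translations have computable Mal'cev coordinates and that
the action on the maximal torus factor is free.
\item The horospherical action of\/ $\ZZ^2$ on\/
$\varLambda\backslash\mathrm{SL}(2,\CC)$ by the matrices\/
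$u_m=\left(\begin{smallmatrix}1&m_1+\mathrm{i} m_2\\0&1\end{smallmatrix}\right)$,
where\/ $\varLambda$ is a torsion-free, cocompact lattice with algebraic
entries.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:main}, it suffices to verify efficiency.

(1) The subshift is uniquely ergodic \cite{LP}, and its measure is computable
as in Lemma~\ref{lem:comp}. There is a $C$ such that every legal pattern of
radius $\rho\ge1$ occurs within distance $C\rho$ of every site. There is also
a $\kappa>0$ such that distinct occurrences of such a pattern are at least
$\kappa\rho$ apart. Otherwise, a pattern with a period $m$ would contain all
legal patterns of radius $|m|$, and $m$ would be a period of the subshift.

Fix a legal pattern $W_n$ of radius $2^n$ for each $n$, in a computable way,
and an integer $D>3C+1+2/\kappa$. The two properties imply that only
boundedly many legal patterns of radius $D2^n$ have $W_n$ at their centre.
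Let $\xi_n(x)$ consist of the position of the nearest occurrence of $W_n$
(with lexicographic tie-breaking) and of the index of the pattern of radius
$D2^n$ around it. This takes $\cO(n)$ bits, and we use
$\xi_1(x),\dots,\xi_n(x)$ as the first $a_n$ digits.

For each index at level $n+1$, tabulate the boundedly many occurrences of
$W_n$ within distance $(3C+1)2^n$ of the centre, with their indices. This
table gives $\xi_n(T^mx)$ from $\xi_{n+1}(x)$ for all $|m|\le2^n$, and the
earlier tables give the earlier digits. The strings are distinct because
$\xi_n$ determines the pattern of radius $(D-C)2^n$ at the origin.

(2) In Lemma~\ref{lem:real}, use the Mal'cev coordinates in the unit cube,
followed by the functions $x(\gamma_{n,i})$ of the torus factor, as in the
proof of Theorem~\ref{thm:pp}. The latter provide the separation. The Mal'cev
coordinates of $T^mx$ arise from $m$ and $x$ by a bounded number of
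polynomial operations and integer parts, so that $\cO(n)$ digits of accuracy
are lost. For large $C$, the integer parts are found correctly unless a
coordinate of some $T^mx$ is within $2^{-(d+1)n}$ of an integer, which has
probability $\cO(2^{-n})$.

(3) The action is ergodic by the Howe--Moore theorem. Represent each coset by
the matrix $g$ that maps a base point $o$ of hyperbolic space into its
Dirichlet domain. As coordinates, take the real and imaginary parts of the
entries, rescaled to $[0,1)$. They are submersions, so have bounded
densities, and their joint distribution is computable.

The point $gu_mo$ has distance $\cO(n)$ from $o$. By cocompactness, every
sufficiently distant point is moved closer to $o$, by at least $2$, by an
element of a fixed finite subset of $\varLambda$. So, $\cO(n)$ such moves and
a bounded number of comparisons give the representative of $T^mx$, with a
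loss of $\cO(n)$ digits. For large $C$, the comparisons are correct unless
some $T^mx$ is within $2^{-(d+1)n}$ of the boundary of the domain. Finally,
if the representatives for $m\ne m'$ were $2^{-Cn}$-close, a non-trivial
element of $\varLambda$ would be conjugate to $(1+\cO(2^{-Cn}))\,u_{m-m'}$.
This is impossible for large $n$, because the traces of such elements stay
away from $2$.
\end{proof}

We finally return to the substitutions of \cite{BG}, but allow them to vary
from step to step. Let $K_1,K_2,\dots$ be arrays with entries $\pm1$, where
$K_n$ is indexed by $\{0,\dots,M_n-1\}^d$ with $M_n\ge2$, and put
$L_n=M_1\cdots M_n$. Equip
\[
   X \, = \, \{\pm1\}\times\prod_{n\ge1}\{0,\dots,M_n-1\}^d
\]
with the uniform measure. The map $T^m$ adds $m$ to $(j_1,j_2,\dots)$ with
carry, which gives $(j_1',j_2',\dots)$, and multiplies the sign by
$\prod_nK_n(j_n)K_n(j_n')$. The signs along a typical orbit form a grid of
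blocks $\pm K_n\otimes\dots\otimes K_1$ of side $L_n$, for each $n$. The
spectral measure of the sign is the Riesz product
\[
   \prod_{n\ge1}\vartheta_n(L_{n-1}\xi), \qquad
   \vartheta_n(\xi) = M_n^{-d}\,\Bigl|\sum_jK_n(j)\,
   \mathrm{e}^{2\pi\mathrm{i}\, j\xi}\Bigr|^2 ,
\]
and the squiral is a case with constant $K_n$. If all arrays have sum $0$,
the action is ergodic, because the product of the sign with a function of
$j_1,\dots,j_{n-1}$ then sums to $0$ over each block of side $L_n$. The
second part of the next result is a measure-theoretic analogue of an
obstruction due to Destombes and Romashchenko \cite{DeR}.

\begin{theorem}\label{thm:limit}
Consider computable sequences\/ $(K_n)$ whose action is ergodic. If\/ $M_n$
is polynomially bounded in\/ $n$, the system has a finite type model. On the
other hand, there is such a sequence whose system is not a measurable factor
of any uniquely ergodic SFT, although it satisfies\/ {\rm (E1)} and\/
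{\rm (E2)} with\/ $a_n=\cO(n)$ and circuits of unrestricted size.
\end{theorem}

\begin{proof}
Let the first $a_n$ digits encode the sign and $j_1,\dots,j_l$, where $l$ is
minimal with $L_l\ge4^{n+1}$. Outside a set of measure $\cO(2^{-n})$, no
$|m|\le2^n$ causes a carry beyond $j_l$. This gives (E1) and (E2), with the
arrays $K_1,\dots,K_l$ stored as tables. As $l\le2n+2$, the first claim
follows from Theorem~\ref{thm:main}.

For the second, take $M_1$ large and even, and $M_{n+1}=L_n^d$, so that
$a_n=\cO(n)$. Let $K_1$ have sum $0$, and suppose $K_1,\dots,K_n$ are chosen.
Consider all nearest-neighbour rules on $n$ symbols, all maps from the
symbols to $\{\pm1\}$, and all patterns on a cube of side $L_{n+1}$ that are
the only admissible pattern with their surface layer. This gives a computable
list of sign patterns, the logarithm of whose length is
\[
   \cO\bigl(n^2+L_{n+1}^{d-1}\log n\bigr) \, = \,
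   \cO\bigl(n^2+M_{n+1}^dL_n^{-1}\log n\bigr).
\]
For large $M_1$, this is at most $M_{n+1}^d/16$. By Hoeffding's inequality, a
random array $K$ makes the normalised correlation of
$K\otimes K_n\otimes\dots\otimes K_1$ with a given pattern at least $1/2$ in
modulus with probability at most $2\exp(-M_{n+1}^d/8)$. It has sum $0$ with
probability at least $1/(M_{n+1}^d+1)$. So, we can compute an array $K_{n+1}$
of sum $0$ such that both blocks of side $L_{n+1}$ differ from every listed
pattern on more than a quarter of the sites.

Suppose that the resulting system is a factor of a uniquely ergodic SFT.
After recoding, the SFT has nearest-neighbour rules, and a function of a
single symbol agrees with the sign with probability greater than $3/4$. Let
$Z<Z'$, in the lexicographic order, be two admissible patterns on a cube with
the same surface layer. Either can be replaced by the other wherever it
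occurs. So, the least admissible pattern on a large cube contains no $Z'$,
and the greatest one contains no $Z$. By the proof of Lemma~\ref{lem:comp},
both have measure $0$.

For large $n$, almost every element of the SFT thus shows a listed pattern on
every cube of side $L_{n+1}$. It then disagrees with its image on more than a
quarter of each block of the latter, which contradicts the ergodic theorem.
\end{proof}

It remains open how fast the circuits in Definition~\ref{def:eff} may be
allowed to grow, and whether the distinctness in (E1) can be weakened to
freeness of the action. It would also be desirable to extend
Theorem~\ref{thm:pp} to groups that are not finitely generated, and
Theorem~\ref{thm:main} to actions of $\RR^d$.

\appendix
\section*{Appendix}

The following result, including its proof, is due to Forbes and Kelley
\cite{FK}. We reproduce it because we need small circuits for the individual
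values. An automaton may use a different transition map at each step.

\begin{lemma}\label{lem:FK}
For\/ $a\ge1$ and\/ $t\ge2$, there is a random function\/
$g\colon\{0,1\}^a\to\{0,1\}$, drawn from an explicit finite family of
circuits of size polynomial in\/ $a$ and\/ $t$, with the following property.
Let\/ $\omega_1,\dots,\omega_n$ be distinct, with\/ $n\le2^t$. For every
automaton with at most\/ $2^t$ states, the probability that it accepts\/
$g(\omega_1)\cdots g(\omega_n)$ is within\/ $2^{-t}$ of the probability that
it accepts a uniformly random word.
\end{lemma}

\begin{proof}
Let $V$ and $W$ be independent random functions whose values are uniform and
$20t$-wise independent bits. One may take one coordinate of a random
polynomial of degree less than $20t$ over the field with $2^a$ elements. We
identify functions with their values at the $\omega_i$, and let $U$ be
uniform in $\{0,1\}^n$.

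Let $f(y)\in\{0,1\}$ indicate acceptance of $y$. For each $i$, we have
$f=\langle p_i,q_i\rangle$, where $p_i(y_1,\dots,y_i)$ is the indicator
vector of the state after $i$ steps, and $q_i(y_{i+1},\dots,y_n)$ is that of
the states which then lead to acceptance. Sort the monomials in the Walsh
expansion of $f$ by the index of their $10t$-th variable. This gives
\[
   f \, = \, f_0+\sum_{i=1}^n\langle\tilde p_i,q_i\rangle ,
\]
where $f_0$ is the part of degree less than $10t$, and $\tilde p_i$ consists
of the monomials of $p_i$ that have degree $10t$ and contain $y_i$.

Substitute $y=V+WU$, with pointwise operations modulo $2$. The expectation of
$f_0$ is then that of $f(U)$. Given $V$ and $W$, the vectors $\tilde p_i$ and
$q_i$ are independent, and $\|q_i\|_2\le2^{t/2}$. Averaging over $U$ retains
only those monomials of $\tilde p_i$ on whose variables $W$ vanishes. They
are orthogonal with respect to $V$, so Parseval's identity bounds the mean
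square norm of this average by $2^{-10t}$. Hence, the expectations of
$f(V+WU)$ and $f(U)$ differ by at most $2^t2^{t/2}2^{-5t}=2^{-7t/2}$.

For fixed $V$ and $W$, the map $U\mapsto f(V+WU)$ is again given by such an
automaton. We can thus iterate $3t$ times with independent copies, and
replace $U$ by
\[
   V_1+W_1\bigl(V_2+W_2(\cdots+W_{3t}U)\bigr).
\]
Let $g$ be this expression with $U=0$. That changes the word with probability
at most $2^t2^{-3t}$, and the total error is at most
$3t\,2^{-7t/2}+2^{-2t}\le2^{-t}$.
\end{proof}

\end{document}
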